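# The optimizers of the fractional Nash and Gagliardo–Nirenberg–Sobolev inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fractional Gagliardo–Nirenberg–Sobolev inequalities bound the $L^q$ norm of a function on $\mathbb R^n$ by its $L^p$ and $\dot H^s$ norms. Frank, Lenzmann and Silvestre classified the optimizers for $p=2$. We classify them for the whole family: for every $n\ge1$, $0<s<1$ and all subcritical $1\le p<q$, the optimizer is unique up to translation, dilation and multiplication by a constant. This also determines the cases of equality in the dual inequalities, which involve an infimal convolution. For the fractional Nash inequality, the optimizer and the sharp constant are expressed through the principal Dirichlet eigenfunction of a ball in $\mathbb R^{n+2}$. The proof rests on an oscillation theorem for fractional Schrödinger operators whose potential need not be monotone.

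*Key Words:* Nash inequality, fractional Laplacian, uniqueness of optimizers, duality.

## 1 Introduction

This paper is about the cases of equality in the fractional *Gagliardo–Nirenberg–Sobolev* (GNS) *inequalities* on $\mathbb R^n$,
$$
\|u\|_q\le S\,\|u\|_p^{1-\theta}\,\|(-\Delta)^{s/2}u\|_2^{\theta},\qquad \frac1q=\frac{\theta(n-2s)}{2n}+\frac{1-\theta}{p}. \tag{1.1}
$$
Here $0<s<1$ and $1\le p<q<2^*$, where $2^*=2n/(n-2s)$ if $n>2s$ and $2^*=\infty$ otherwise. The sharp constant is denoted by $S$. The case $p=1$, $q=2$ is the fractional *Nash inequality*.

For $s=1$, explicit optimizers were found by Carlen and Loss [CLo] for the Nash inequality, and by Del Pino and Dolbeault [DD] along curves of exponents. For other exponents no formula is known, and the optimizer is identified by uniqueness theorems for ordinary differential equations [K, KZ, ST]. Carlen and Lieb [CL] obtained the sharp Nash inequality from a dual inequality. Their model was the duality through which Lieb's theorem [L] yields the sharp *fractional* Sobolev inequality, which is the endpoint $q=2^*$ of (1.1). This leads to the question of what the optimizers of the fractional inequalities are when $q<2^*$.

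Optimizers exist (see [BFV], and Section 5), and after normalization they solve
$$
(-\Delta)^su=u^{q-1}-u^{p-1}\qquad\text{on }\{u>0\}. \tag{1.2}
$$
For $p=2$, uniqueness was proved by Frank and Lenzmann [FL] for $n=1$, and by Frank, Lenzmann and Silvestre [FLS] for all $n$. Some other equations of the form $(-\Delta)^su+u=g(u)$ are treated in [LS, BDG], and the logarithmic equation in [APZ]. On the line, Jiang, Zeng and Zhou [JZZ] prove uniqueness of all positive solutions for a class of equations that includes (1.2) for certain $s$ and certain $1<p\le2\le q$. We know of no classification for $p\neq2$ in dimensions $n\ge2$, and of none for the fractional Nash inequality in any dimension. Theorem 2.1 covers all cases.

There are two obstacles when $p\ne2$. The first is that [FLS] depends on the fact that the second radial eigenfunction of $(-\Delta)^s+V$ changes sign only once if $V$ is radially nondecreasing. The potential that comes from (1.2) is $(p-1)u^{p-2}-(q-1)u^{q-2}$, which in general lacks this property when $p>2$ or $q<2$. In Section 3 we replace monotonicity of $V$ by a condition on $((-\Delta)^s+V)\psi$ for a single positive function $\psi$. The two scalings of the problem supply such a function.

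The second obstacle is the behavior of (1.2) at $u=0$. The equation has no mass term for $p>2$, it is not Lipschitz for $p<2$, and it has a free boundary for $p=1$. We therefore never linearize (1.2) itself. In Section 4 we prove uniqueness for a class of regular nonlinearities, with a Lipschitz estimate that stays uniform as they become singular at $0$. In Section 5 this estimate shows that a perturbed minimization problem cannot distinguish between two optimizers of (1.1).

Several ingredients come from earlier work. The count of nodal domains of the extension, and the combination of nondegeneracy with continuation, are from [FL, FLS]. The use of the open condition $w(0)\int w<0$ in a continuation argument is due to Fall and Weth [FW]. Testing with combinations of $u$ and $x\cdot\nabla u$, under a monotonicity assumption on $tf'(t)/f(t)$, goes back to [K, KZ].

We write $\Lambda=(-\Delta)^s$ and $K(x)=c_{n,s}|x|^{-n-2s}$, so that
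$$
\Lambda u(x)={\rm p.v.}\!\int K(x-y)(u(x)-u(y))\,dy,\qquad D(u):=\|\Lambda^{1/2}u\|_2^2=\tfrac12\iint K(x-y)|u(x)-u(y)|^2\,dx\,dy .
$$
For a ball $B$, $H^s_0(B)$ is the space of $H^s(\mathbb R^n)$ functions that vanish outside $B$. "Symmetric decreasing" means nonnegative, radial and nonincreasing. We use freely Kato's inequality, the strong maximum principle, the Perron–Frobenius theorem, and the interior Hölder and Schauder estimates for $\Lambda$. We also use the bound $\|w\|_{C^s(\mathbb R^n)}\le C\|w\|_2$ for solutions $w\in H^s_0(B)$ of $(\Lambda+V)w=0$ in $B$, where $C$ depends on $V$ only through $\|V\|_\infty$ (see [RS] and [FW, Section 2]).

## 2 The optimizers and the dual inequality

**2.1 THEOREM (Classification of optimizers).** *Let $n\ge1$, $0<s<1$ and $1\le p<q<2^*$. There is a symmetric decreasing solution $U\not\equiv0$ of (1.2) such that a function $u\in L^p(\mathbb R^n)$ with $D(u)<\infty$ gives equality in (1.1) if and only if*
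$$
u(x)=c\,U(b(x-x_0))\qquad\text{for some } c\in\mathbb C,\ b>0,\ x_0\in\mathbb R^n .
$$

The proof is in Section 5. For the Nash inequality, $U$ and $S$ are computed in Section 6.

Following [CL], the dual of (1.1) is a bound on an infimal convolution. Let $X$ be the Banach space of real $u\in L^p$ with $D(u)<\infty$, and let $\|g\|_{\dot H^{-s}}=\sup\{\int gu: u\in X,\ D(u)\le1\}$. For real $g\in L^{q'}$ define
$$
\mathcal G(g)=\inf_{h\in L^{p'}}\Big\{\tfrac12\|g-h\|^2_{\dot H^{-s}}+\|h\|_{p'}\Big\}.
$$

**2.2 COROLLARY (The dual form).** *For all real $g\in L^{q'}(\mathbb R^n)$,*
$$
\mathcal G(g)\le\frac{2-\theta}{2\theta}\big(\theta S\|g\|_{q'}\big)^{2/(2-\theta)} .
$$
*Equality holds for $g\neq0$ if and only if $g=\pm\,\theta^{-1}D(u)\|u\|_q^{-q}\,u^{q-1}$, where $u=cU(b(\cdot-x_0))$ and $c>0$ is fixed by $\|u\|_p=1$.*

*Proof.* By the Fenchel–Rockafellar theorem [R], $\mathcal G(g)$ is the supremum of $\int gu-\frac12D(u)$ over $u\in X$ with $\|u\|_p\le1$. A maximizing sequence is bounded in $L^q$, so the supremum is attained by weak lower semicontinuity. For a maximizer $u$,
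$$
\mathcal G(g)\le\|g\|_{q'}\|u\|_q-\tfrac12D(u)\le S\|g\|_{q'}D(u)^{\theta/2}-\tfrac12D(u).
$$
Maximizing the right side over the value of $D(u)$ gives the inequality. Equality means that $g$ is a positive multiple of $|u|^{q-2}u$, that $u$ is an optimizer of (1.1) with $\|u\|_p=1$, and that $\theta\int gu=D(u)$. Now apply Theorem 2.1. ∎

Theorem 2.1 will be deduced from a result on the equation $\Lambda u=f(u)$. For $f\in C^1[0,\infty)\cap C^\infty(0,\infty)$ put $\gamma(t)=tf'(t)/f(t)$. We call $f$ *admissible* if:

(F1) $f(0)=f(1)=0$, $f'(0)<0$, $f<0$ on $(0,1)$, and $f'>0$ on $[1,\infty)$;

(F2) $\gamma$ is strictly decreasing on $(1,\infty)$, and $0<\gamma(\infty)<2^*-1$;

(F3) $\gamma\le\max\{1,\gamma(\infty)\}$ on $(0,1)$.

Convexity is not required. For example, the saturable nonlinearity $t(t^2-1)/(1+ct^2)$, $c>0$, is admissible for all $n$ and $s$.

A *ground state* of $f$ is a bounded, symmetric decreasing solution $u\not\equiv0$ of $\Lambda u=f(u)$ in $\mathbb R^n$, vanishing at infinity, such that
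$$L=\Lambda-f'(u)$$
has at most one negative eigenvalue on the radial functions in $L^2$. Eigenvalues are always counted with multiplicity.

**2.3 THEOREM (Uniqueness of ground states).** *Every admissible $f$ has exactly one ground state $u$, and $\ker L={\rm span}\{\partial_1u,\dots,\partial_nu\}$.*

We make no claim about solutions of higher Morse index, which play no role for (1.1).

## 3 Sign changes of the second radial eigenfunction

The aim of this section is Theorem 3.3. For a radial function $v$ write $\dot v(r)=v'(r)/r$, with $\dot v(0)=v''(0)$.

Let $J(r,\rho)$ be the average of $K(x-y)$ over $|y|=\rho$, where $|x|=r$. Since $\Delta K>0$ away from $0$, we have $\partial_rJ>0$ for $0<r<\rho$. Symmetry and homogeneity give $J(r,\rho)=r^{-n-2s}J(\rho/r,1)$. Thus
$$
\partial_rJ(r,\rho)>0\quad(0<r<\rho),\qquad \partial_rJ(r,\rho)<0\quad(r>\rho). \tag{3.1}
$$

**3.1 LEMMA (Flat crossings).** *Let $v\not\equiv0$ be bounded, continuous and radial, and smooth near $\{|x|=r_0\}$, where $r_0\ge0$. Suppose that $v\ge0$ for $r\le r_0$, that $v\le0$ for $r\ge r_0$, and that $\dot v(r_0)=0$. Then $(\Lambda v)^{\displaystyle\cdot}(r_0)>0$.*

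*Proof.* Let $|x_0|=r_0>0$. The sign condition forces $v''(r_0)=0$, so $v$ vanishes to third order at $x_0$. Cutting $v$ off smoothly in an $\varepsilon$-ball around $x_0$ therefore changes $\nabla\Lambda v(x_0)$ by $O(\varepsilon^{2-2s})$. Hence $\nabla\Lambda v(x_0)=-\int v(y)\nabla K(x_0-y)\,dy$, and the integral converges absolutely. By (3.1),
$$
(\Lambda v)'(r_0)=-\int v(y)\,\partial_rJ(r_0,|y|)\,dy>0 .
$$
If $r_0=0$, then $v=O(r^4)$, and in the same way $\Delta\Lambda v(0)=-\int v\,\Delta K>0$. ∎

In the rest of this section $B$ is a ball centered at $0$. Eigenfunctions are radial and belong to $H^s_0(B)$, and eigenvalues are counted among radial functions.

**3.2 LEMMA (No second sign change).** *Let $V$ be bounded and radial, and let $w$ be a second eigenfunction of $\Lambda+V$ in $B$. If $w(0)>0$, $\int w<0$ and $w(\rho)<0$, then $w\le0$ for $r\ge\rho$.*

*Proof.* This is the argument of [FLS, FW]. Let
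$$W(x,t)=c\int t^{2s}(t^2+|x-y|^2)^{-(n+2s)/2}\,w(y)\,dy$$
be the $s$-harmonic extension of $w$. The sets $\{W>0\}$ and $\{W<0\}$ are connected in the closed half-space $t\ge0$. This form of Courant's theorem holds for every bounded radial $V$ [FW, Section 2].

Regard $W$ as a function on the quadrant $r,t\ge0$. Since $\int w<0$, we have $W(0,t_0)<0$ for large $t_0$. So a path in $\{W<0\}$ joins $(\rho,0)$ to $(0,t_0)$. It separates $(0,0)$ from every point $(r,0)$ with $r>\rho$ that is not on the path. Such a point cannot belong to $\{W>0\}$. ∎

**3.3 THEOREM (Oscillation without monotonicity).** *Let $V$ be radial and smooth on $\overline B$. Suppose there is a smooth, bounded, radial $\psi>0$ on $\mathbb R^n$ such that the positive part of*
$$h=-(\Lambda+V)\psi$$
*is radially nonincreasing in $B$. If the second eigenvalue of $\Lambda+V$ in $B$ is $0$, then it is simple, and the eigenfunction $w$ can be chosen so that*
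$$
(w/\psi)_+\ \text{ is radially nonincreasing.} \tag{3.2}
$$
*In particular, $w$ changes sign exactly once.*

For $\psi=1$ this contains the case of smooth nondecreasing potentials, which is due to Fall and Weth [FW, Theorem 1.1]. We use their theorem only for $\Lambda$ itself: its second eigenfunction in $B$ can be chosen positive and decreasing in a concentric ball, and negative in the remaining open shell.

*Proof.* **Step 1: a family of eigenvalue problems.** Consider triples $(\psi,a,b)$, where $\psi>0$ is smooth, bounded and radial, and $a,b\ge0$ are continuous and radial on $\overline B$. We require that $ab=0$, and that $a\not\equiv0$ be nonincreasing and smooth where it is positive. For $x\in B$ put
$$\kappa(x)=\int_{B^c}K(x-y)\psi(y)\,dy .$$
This function is positive and, by (3.1), strictly increasing. The ground state representation (see [FS]) reads
$$
D(v)-\int\frac{\Lambda\psi}{\psi}v^2=\frac12\iint K(x-y)\psi(x)\psi(y)\Big(\frac v\psi(x)-\frac v\psi(y)\Big)^2dx\,dy \tag{3.3}
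$$
for $v\in C_c^\infty$. Keeping only the pairs with one point outside $B$, and using density, we get
$$
\mathcal A(v):=D(v)+\int\frac{b-\Lambda\psi}{\psi}v^2\ \ge\ \int\frac{b+\kappa}{\psi}v^2,\qquad v\in H^s_0(B). \tag{3.4}
$$
Thus $\mathcal A$ is equivalent to $D$ on $H^s_0(B)$, and the problem
$$
\Lambda w=\frac{\Lambda\psi+\mu a-b}{\psi}\,w\quad\text{in }B \tag{3.5}
$$
has eigenvalues $0<\mu_1<\mu_2\le\cdots$, with a positive first eigenfunction. By the min-max principle, $\mu=\mu_2$ exactly when $0$ is the second eigenvalue of $\Lambda-(\Lambda\psi+\mu a-b)/\psi$.

The theorem concerns the triple $(\psi,h_+,h_-)$, for which $\mu_2=1$. Note that $h_+\not\equiv0$ by (3.4). Choose a smooth nonincreasing $a_1\ge0$, $a_1\not\equiv0$, supported in $\{h>0\}$. Join $(\psi,h_+,h_-)$ to $(1,a_1,0)$, and this triple to $(1,1,0)$, by line segments. This gives a path of triples of the required kind, parametrized by $\tau\in[0,1]$.

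Let $\Sigma$ be the set of pairs $(\tau,w)$, where $w$ solves (3.5) with $\mu=\mu_2(\tau)$ and $\|w\|_2=1$. Since $\mu_2$ is continuous, the $C^s$ bound shows that $\Sigma$ is compact in $[0,1]\times C(\overline B)$. Let $\Sigma^+$ be the subset on which (3.2) holds, with $\psi=\psi_\tau$. It is closed. We show that it is also open in $\Sigma$.

Let $(\tau,w)\in\Sigma^+$ and $\zeta=w/\psi$. By orthogonality to the first eigenfunction, $w$ takes both signs in $\{a>0\}$. Hence $\{w>0\}$ is a ball of radius $r_1>0$, compactly contained in $B$, and $a(r_1)>0$.

**Step 2: $\dot\zeta<0$ on $[0,r_1]$.** Suppose that $\dot\zeta(r_0)=0$ for some $r_0\in[0,r_1]$. By (3.2), $v=w-\zeta(r_0)\psi$ satisfies the hypotheses of Lemma 3.1. Near $r_0$ we have $b=0$, so that
$$\Lambda v=\frac{\Lambda\psi}{\psi}\,v+\mu a\zeta .$$
Therefore $(\Lambda v)^{\displaystyle\cdot}(r_0)=\mu\,\dot a(r_0)\zeta(r_0)\le0$, contrary to the lemma.

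**Step 3: $\int w<0$.** Put $\Theta=\mu a-b-\kappa$. Then $\Theta>\Theta(r_1)$ for $r<r_1$, and $\Theta<\Theta(r_1)$ for $r>r_1$. Testing (3.5) with $w_-$ and using (3.4) gives
$$
-\int\frac{\Theta}{\psi}w_-^2\le \mathcal A(w_-)-\mu\int\frac a\psi w_-^2=D(w_+,w_-)<0 .
$$
So $\Theta$ is positive somewhere beyond $r_1$, and hence $\Theta(r_1)>0$.

Next let $d$ be the distance to $\partial B$. Test (3.5) with $\psi\chi_j$, where $\chi_j\in C_c^\infty(B)$ is a standard cutoff at distance $1/j$ from $\partial B$. In $B$ we have $|w|\le Cd^s$ and $|\Lambda(\psi\chi_j)|\le Cd^{-2s}$, and $\Lambda(\psi\chi_j)\to\Lambda\psi+\kappa$ pointwise. Dominated convergence gives $\int\Theta w=0$. Consequently
$$
\Theta(r_1)\int w=-\int(\Theta-\Theta(r_1))\,w<0 .
$$

**Step 4: conclusion.** By Step 2 there is $\rho>r_1$, less than the radius of $B$, with $a(\rho)>0$ and $\dot\zeta<0$ on $[0,\rho]$. In particular $w(\rho)<0$. For parameters close to $\tau$, the coefficients of (3.5) are uniformly smooth near $\{r\le\rho\}$. So if $(\tilde\tau,\tilde w)\in\Sigma$ is close to $(\tau,w)$, then $\tilde w$ is close to $w$ in $C^2(\{r\le\rho\})$. It follows that $\tilde w/\psi_{\tilde\tau}$ decreases on $[0,\rho]$, that $\tilde w(0)>0>\tilde w(\rho)$, and that $\int\tilde w<0$. By Lemma 3.2, $(\tilde\tau,\tilde w)\in\Sigma^+$. Thus $\Sigma^+$ is open.

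Let $T$ be the projection of $\Sigma^+$ to $[0,1]$. For $\tau\in T$ the eigenvalue $\mu_2$ is simple. Otherwise the unit sphere of the eigenspace would be connected, and would lie in $\Sigma^+$. This is impossible, because (3.2) implies $w(0)>0$ and so cannot hold for both $w$ and $-w$.

The set $T$ is compact. Its complement is the projection of the compact set of those $(\tau,w)\in\Sigma$ for which neither $(\tau,w)$ nor $(\tau,-w)$ is in $\Sigma^+$. By the theorem of Fall and Weth, $1\in T$. Hence $T=[0,1]$. ∎

## 4 Ground states for admissible nonlinearities

In this section we prove Theorem 2.3, together with the uniform estimate of Lemma 4.4. Let $Y\subset L^2$ be the space of functions bounded by a multiple of $(1+|x|)^{-n-2s}$.

**4.1 LEMMA (Basic properties).** *Let $u$ be a ground state of an admissible $f$, and let $z=-x\cdot\nabla u\ge0$. Then $u$ is positive and smooth, the functions $u,\nabla u,z$ belong to $Y\cap H^{2s}$, and*
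$$
L\nabla u=0,\qquad Lz=-2sf(u),\qquad Lu=f(u)-uf'(u). \tag{4.1}
$$
*On functions odd in $x_1$, the lowest eigenvalue of $L$ is $0$, and it is simple. Every eigenfunction of $L$ with eigenvalue $\le0$ that is orthogonal to all $\partial_ju$ is radial.*

*Proof.* These arguments are standard; compare [FLS]. For $m_0>0$, the kernel of $(\Lambda+m_0)^{-1}$ is positive, integrable and $O(|x|^{-n-2s})$ [FLS, Appendix C]. Writing $u=(\Lambda+m_0)^{-1}(m_0u+f(u))$ with $m_0$ large gives $u>0$. Schauder estimates show that $u$ is smooth and that $\nabla u$ is bounded.

The resolvent is bounded on $L^\infty$ and on $Y$. Hence, for bounded $V$ with limit $m_0>0$ at infinity,
$$
w\in L^\infty,\quad (\Lambda+V)w\in Y\quad\Longrightarrow\quad w\in Y\cap H^{2s}. \tag{4.2}
$$
To see this, split $V-m_0$ into a compactly supported part and a uniformly small part, and sum a Neumann series. The identities (4.1) follow from the equation by translation and dilation. Now apply (4.2) to $u$, then to $\nabla u$, and then to $z$.

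The heat kernel of $\Lambda$ is strictly decreasing. So $e^{-tL}$, acting on functions odd in $x_1$, improves positivity on $\{x_1>0\}$. Since $\partial_1u$ has one sign there, it is the simple lowest eigenfunction. The same holds in every direction. An eigenfunction as in the last statement therefore has no odd part under any reflection, and is radial. ∎

We need estimates for families of nonlinearities that may degenerate at $0$. Call a set $\mathcal F$ of admissible nonlinearities *tame* if every sequence in $\mathcal F$ has a subsequence $f_k$ with the following properties:

(T1) $f_k\to f$ in $C^\infty_{\rm loc}(0,\infty)$, where $f<0$ on $(0,1)$, $f'>0$ on $[1,\infty)$, and $tf'/f$ is strictly decreasing on $(1,\infty)$;

(T2) $f_k$ and $\gamma_k=tf_k'/f_k$ are bounded on $(0,\frac12]$, uniformly in $k$;

(T3) there is $m\in(0,2^*-1)$ such that $\gamma_k(t_k)\to m$ whenever $t_k\to\infty$.

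The limit $f$ need not be admissible. It may, for instance, be $t^{q-1}-1$.

**4.2 LEMMA (Compactness).** *Let $f_k$ be admissible and satisfy (T1)–(T3), and let $u_k$ be a ground state of $f_k$. A subsequence converges uniformly to a symmetric decreasing function $u$ that vanishes at infinity and has $u(0)>1$. On $\{u>0\}$ the convergence is locally smooth, $\Lambda u=f(u)$, and $\dot u<0$.*

*Proof.* Since $\Lambda u_k(0)>0$, we have $M_k:=u_k(0)>1$. Suppose that $M_k\to\infty$. By (T3), $g_k(t)=f_k(M_kt)/f_k(M_k)$ tends to $t^m$ locally uniformly on $(0,1]$. For fixed $t$ and large $k$ we have $f_k(M_k)\ge f_k(2)/g_k(t)$, so $f_k(M_k)\to\infty$. Moreover $-C/f_k(M_k)\le g_k\le g_k(t)$ on $[0,t]$. The convergence is therefore uniform on $[0,1]$.

Suitable dilates $v_k$ of $u_k/M_k$ solve $\Lambda v_k=g_k(v_k)$. Along a subsequence they converge locally uniformly to a symmetric decreasing $v$ with
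$$\Lambda v=v^m,\qquad v(0)=1 .$$
Mollifying the first Dirichlet eigenfunction of the ball of radius $\frac12$ gives a smooth $\varphi\ge0$, supported in the unit ball, with $\varphi(0)>0$ and $\Lambda\varphi\le C\varphi$ on $\mathbb R^n$. Then
$$
\int v^m\varphi(x/R)\,dx=R^{n-2s}\int v(Rx)\Lambda\varphi(x)\,dx\le CR^{-2s}\int v\,\varphi(x/R)\,dx .
$$
For $m\le1$ this fails when $R$ is large. For $m>1$ it gives $v(R)^{m-1}\le CR^{-2s}$. If $n\le2s$, the middle expression then tends to $0$, which is again impossible.

If $n>2s$, the decay of $v$ shows that the Riesz potential of $v^m$ is bounded and vanishes at infinity. Bounded $s$-harmonic functions are constant, so $v=c|x|^{2s-n}*v^m$. By a theorem of Li [Li, Theorem 1.4], this equation has no bounded positive solution for $0<m<(n+2s)/(n-2s)$. Hence $M_k$ is bounded.

Now $u_k$ and $\Lambda u_k$ are uniformly bounded, so a subsequence converges locally uniformly to some $u$ with $u(0)\ge1$. On $\{u>0\}$ the convergence is locally smooth and $\Lambda u=f(u)$.

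Suppose that $\ell=u(\infty)>0$. Translating the equation to infinity gives $f(\ell)=0$. So $\ell=1$, and $f'(u)\ge c>0$ everywhere. By dilation, $D(w)-\int f'(u)w^2$ is then negative definite on some two-dimensional space of radial test functions. The same is true with $f_k'(u_k)$ for large $k$, contrary to the definition of a ground state.

Thus $\ell=0$, and monotonicity makes the convergence uniform. Since $f(u(0))=\Lambda u(0)>0$, we have $u(0)>1$. Finally, if $\dot u(r_0)=0$ at a point where $u>0$, then $(\Lambda u)^{\displaystyle\cdot}(r_0)=0$. This contradicts Lemma 3.1 for $u-u(r_0)$. ∎

**4.3 THEOREM (Uniform nondegeneracy).** *Let $\mathcal F$ be tame and let $G\in C_c^\infty(1,\infty)$. For every ground state $u$ of every $f\in\mathcal F$, the operator $L$ is invertible on the radial functions in $L^2$, and*
$$
\int|f(u)|\,\big|L^{-1}G'(u)\big|\,dx\le C, \tag{4.3}
$$
*where $C$ depends only on $n$, $s$, $\mathcal F$ and $G$.*

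*Proof.* It suffices to show that every sequence of pairs $(f_k,u_k)$ has a subsequence along which the conclusion holds with one constant. So we may assume (T1)–(T3) and the conclusion of Lemma 4.2. In this proof $f$ and $u$ denote the limits, $k$ is large, and $B=\{u>\frac14\}$.

**Step 1: a weighted eigenvalue problem.** Fix $M>\sup_ku_k(0)$, and choose $\frac12<t_0<t_1<1$ with $f'>0$ on $[t_0,M]$. For a small constant $c>0$ put
$$
\psi_k=z_k+cu_k>0,\qquad h_k(t)=2sf_k(t)+c\big(tf_k'(t)-f_k(t)\big).
$$
By (4.1), $L_k\psi_k=-h_k(u_k)$. Since $h_k=f_k\,(2s+c(\gamma_k-1))$, (T1) and (T2) let us fix $c$ so that $h_k<0$ on $(0,t_1]$ and $h_k'>0$ on $[t_0,M]$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,t_0]$ and $\chi=1$ on $[t_1,\infty)$. Put $\omega_k=\chi(u_k)/\psi_k$. These weights are supported in $B$. On $\overline B$ we have uniform limits $\omega_k\to\omega$ and $\psi_k\to\psi>0$. For every $\nu\ge0$, the function
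$$
-(L_k-\nu\omega_k)\psi_k=(h_k+\nu\chi)(u_k) \tag{4.4}
$$
has a radially nonincreasing positive part.

For a large constant $C_0$, the operator $A_k=L_k+C_0\omega_k$ satisfies $A_k\psi_k>0$. By (3.3) and Fatou's lemma, for $w\in H^s$,
$$
\langle w,A_kw\rangle\ge\frac12\iint K(x-y)\psi_k(x)\psi_k(y)\Big(\frac w{\psi_k}(x)-\frac w{\psi_k}(y)\Big)^2dx\,dy+\int\frac{A_k\psi_k}{\psi_k}w^2 . \tag{4.5}
$$
The essential spectrum of $A_k$ begins at $-f_k'(0)>0$. So $A_k$ is coercive on $H^s$, although perhaps not uniformly in $k$.

It follows that the radial problem $L_kw=\nu\omega_kw$ has eigenvalues $-C_0<\nu_{1,k}<\nu_{2,k}\le\cdots$. Its eigenfunctions form an orthonormal basis of the radial part of $L^2(\omega_k\,dx)$, and the first one, $\phi_k$, is positive. Since $u_k$ is a ground state, $\nu_{2,k}\ge0$. We show that $\nu_{1,k}$ and $\nu_{2,k}$ stay away from $0$.

**Step 2: the first eigenvalue.** Since $L_k\nabla u_k=0$,
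$$
\big\langle|\nabla u_k|,L_k|\nabla u_k|\big\rangle=-\iint K(x-y)\Big(|\nabla u_k(x)||\nabla u_k(y)|-\nabla u_k(x)\cdot\nabla u_k(y)\Big)dx\,dy .
$$
The integrand is nonnegative. Its integral over $B\times B$ is bounded away from $0$, because $\dot u<0$ in $B$. As $\int\omega_k|\nabla u_k|^2$ is bounded, $\limsup\nu_{1,k}<0$.

**Step 3: the second eigenfunction.** Fix $k$, and consider the same eigenvalue problem in $H^s_0(\{|x|<R\})$. Its second eigenvalue decreases to $\nu_{2,k}$ as $R\to\infty$, so it is nonnegative. By (4.4), Theorem 3.3 applies to its second eigenfunction. Normalized in $L^2(\omega_k\,dx)$, these eigenfunctions are bounded in $H^s$. Letting $R\to\infty$ gives a radial $w_k\in H^{2s}$ with
$$
L_kw_k=\nu_{2,k}\,\omega_kw_k,\qquad\int\omega_kw_k^2=1,\qquad (w_k/\psi_k)_+\ \text{nonincreasing}.
$$
Since $\int\omega_kw_k\phi_k=0$, there is $r_k\in(0,\infty)$ such that $w_k\ge0$ for $r<r_k$ and $w_k\le0$ for $r>r_k$.

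**Step 4: the second eigenvalue.** Suppose that $\nu_{2,k}\to0$ along a subsequence. By (4.5), $w_k/\psi_k$ and $\phi_k/\psi_k$ have bounded Gagliardo seminorms on $B$. By their normalization and Poincaré's inequality, they are bounded in $H^s(B)$. So we may assume that $w_k\to w$ and $\phi_k\to\phi$ in $L^2(B)$, where
$$\int\omega w^2=\int\omega\phi^2=1,\qquad\int\omega w\phi=0 .$$
For some constant $C$ we have $(\Lambda+C)\phi_k\ge0$ in $B$. The same inequality holds for $\phi_k1_B$, and hence for $\phi1_B$. So $\phi>0$ almost everywhere in $B$, and $w$ takes both signs in $B$. Since $(w/\psi)_+$ is nonincreasing, $w>0$ near the origin.

Kato's inequality gives $L_k(w_k)_\pm\le\nu_{2,k}\,\omega_k(w_k)_\pm$. Test these inequalities, and the equation for $w_k$, with $z_k$ and $u_k$. By (4.1),
$$
-\int(w_k)_-\,f_k(u_k)\le o(1), \tag{4.6}
$$
$$
\int(w_k)_+\big(f_k(u_k)-u_kf_k'(u_k)\big)\le o(1), \tag{4.7}
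$$
$$
\int w_k\big(f_k(u_k)-\beta_ku_kf_k'(u_k)\big)=o(1) \tag{4.8}
$$
for any $\beta_k\in[0,1]$. Put $\ell_k=u_k(r_k)$. Along a subsequence, one of three cases occurs.

*(1) $\ell_k\le1$.* Then $f_k(u_k)\le0$ wherever $w_k<0$. So (4.6) gives $w_-f(u)=0$ in $B$. As $\{u=1\}$ is a null set, $w_-=0$, a contradiction.

*(2) $\ell_k>1$ and $\gamma_k(\ell_k)\le1$.* By (F2), the integrand in (4.7) is nonnegative.

*(3) $\ell_k>1$ and $\gamma_k(\ell_k)>1$.* Take $\beta_k=1/\gamma_k(\ell_k)$. By (F2) and (F3), $f_k(t)-\beta_ktf_k'(t)$ is nonnegative for $t\ge\ell_k$ and nonpositive for $t\le\ell_k$. So the integrand in (4.8) is nonnegative.

In cases (2) and (3), we restrict the integral to a small ball around the origin, on which $w>0$ and $u>1$, and pass to the limit. This gives $f(u)=\beta uf'(u)$ on that ball, for a constant $\beta$. This is impossible, since $u$ and $tf'/f$ are strictly monotone. Hence $\liminf\nu_{2,k}>0$.

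**Step 5: the estimate.** By Steps 2 and 4, $L_k$ has no radial kernel, so it is invertible on radial functions. Let $v=L_k^{-1}G'(u_k)$. Since $G'(u_k)=\omega_k\psi_kG'(u_k)$, the eigenfunction expansion gives $\int\omega_kv^2\le C$. Therefore $\int|v|\,f_k(u_k)_+\le C$.

Kato's inequality gives $L_k|v|\le|G'(u_k)|$. Testing with $z_k$, we obtain
$$
2s\int|v|\,f_k(u_k)_-\le2s\int|v|\,f_k(u_k)_++\int|G'(u_k)|\,z_k\le C .
$$
This proves (4.3). ∎

*Proof of Theorem 2.3.* Fix $m\in(1,2^*-1)$ and define
$$
f_\tau(t)={\rm sgn}(t-1)\,|f(t)|^{1-\tau}\,|t^m-t|^\tau,\qquad0\le\tau\le1 .
$$
Then $\gamma_\tau=(1-\tau)\gamma+\tau\gamma_1$, where $\gamma_1(t)=m+(m-1)/(t^{m-1}-1)$. The zeros of $f$ and of $t^m-t$ at $0$ and $1$ are simple. So $f_\tau$ has the required smoothness, satisfies (F1) and (F2), and depends continuously on $\tau$ in $C^1[0,M]$ for every $M$. On $(0,1)$ we have $\gamma_1\le1$, and hence
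$$\gamma_\tau\le(1-\tau)\max\{1,\gamma(\infty)\}+\tau\le\max\{1,\gamma_\tau(\infty)\}.$$
Thus each $f_\tau$ is admissible, and the family is tame. Theorem 4.3 and Lemma 4.1 give the statement about $\ker L$. With Step 2 above, they also show that $L$ has exactly one negative eigenvalue on all of $L^2$.

Let $u$ be a ground state of $f_{\tau_0}$, and put $m_0=-f_{\tau_0}'(0)$. Extend $f_\tau$ as an odd function, and consider the equation
$$v-(\Lambda+m_0)^{-1}(m_0v+f_\tau(v))=0$$
for continuous radial $v$ vanishing at infinity. The derivative in $v$ at $(\tau_0,u)$ is the identity minus a compact operator. It is injective by (4.2) and Theorem 4.3. The implicit function theorem gives a locally unique branch of solutions $u_\tau$.

These solutions are ground states for $\tau$ near $\tau_0$. Indeed, $f_\tau'(u_\tau)$ depends continuously on $\tau$ in $L^\infty$. So the linearized operator still has just one nonpositive eigenvalue on radial functions, and at most one on functions odd in $x_1$. By (4.2), $\partial_1u_\tau$ is an odd eigenfunction with eigenvalue $0$. It must be the lowest one, so it has one sign on $\{x_1>0\}$. As $u_\tau(0)>0$ and $u_\tau$ vanishes at infinity, $u_\tau$ is symmetric decreasing.

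Conversely, if $\tau_k\to\tau_0$, then by Lemma 4.2 any ground states of $f_{\tau_k}$ have a uniformly convergent subsequence. The potentials converge uniformly too, so the limit is a ground state of $f_{\tau_0}$. Hence the number of ground states of $f_\tau$ is finite and locally constant.

By [FLS, Section 3, in particular Theorem 4], the equation $\Lambda u+u=u^m$ has exactly one positive $H^s$ solution of Morse index one, up to translation, and a translate of it is bounded and symmetric decreasing. So the number is $1$ at $\tau=1$, and therefore also at $\tau=0$. ∎

**4.4 LEMMA (Dependence on the nonlinearity).** *Let $\mathcal F$, $G$ and $C$ be as in Theorem 4.3. Let $\tau\mapsto f_\tau\in\mathcal F$ be continuously differentiable into $C^1[0,M]$ for every $M$, and suppose that $|\partial_\tau f_\tau|\le C_1|f_\tau|$. Then the ground states $u_\tau$ satisfy*
$$\Big|\frac d{d\tau}\int G(u_\tau)\Big|\le CC_1 .$$

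*Proof.* By uniqueness and the implicit function theorem, $u_\tau$ is continuously differentiable in the uniform norm, and $L\,\partial_\tau u_\tau=(\partial_\tau f_\tau)(u_\tau)\in Y$. By (4.2), $\partial_\tau u_\tau\in H^{2s}$. So the derivative equals $\int(\partial_\tau f_\tau)(u_\tau)\,L^{-1}G'(u_\tau)$, and (4.3) applies. ∎

## 5 Proof of Theorem 2.1 concerning the optimizers

We first fix the two scalings. Put
$$
E(u)=\tfrac12D(u)+\tfrac1p\|u\|_p^p,\qquad I(\sigma)=\inf\big\{E(u):\tfrac1q\|u\|_q^q=\sigma\big\}.
$$
The dilation $u\mapsto t^{n/q}u(tx)$ preserves $\|u\|_q$. It multiplies $D(u)$ by $t^\alpha$ and $\|u\|_p^p$ by $t^{-\beta}$, where $\alpha=2n/q-n+2s>0$ and $\beta=n(1-p/q)>0$. Minimizing over $t$ shows that the minimizers for $I(\sigma)$ are optimizers of (1.1), and that every optimizer is a multiple of a dilate of a minimizer. It also shows that
$$
I(\sigma)=I(1)\,\sigma^{\varkappa},\qquad I(1)>0,\qquad \varkappa=\frac{2\beta+p\alpha}{q(\alpha+\beta)}=1-\frac{2s(q-p)}{q(\alpha+\beta)}\in(0,1).
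$$

Fix $\sigma$ by $I'(\sigma)=1$, and let $\mathcal M$ be the set of symmetric decreasing minimizers. Every $u\in\mathcal M$ minimizes $E(u)-I(\frac1q\|u\|_q^q)$ without constraint. Hence it satisfies (1.2) in the open ball, possibly $\mathbb R^n$, on which it is positive. Varying $u$ by a constant factor gives
$$
D(u)=\|u\|_q^q-\|u\|_p^p . \tag{5.1}
$$
In particular, $u>1$ near the origin. We must show that $\mathcal M$ has exactly one element.

Next we regularize the two powers. Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Let $\xi$ be smooth and positive on $(0,\infty)$, proportional to $t$ near $0$, and equal to $t^{p-1}$ for $t\ge1$. We choose it so that $t\xi'/\xi$ lies between $1$ and $p-1$. For $0<\delta\le\frac14$, define even functions $N_\delta$ and $P_\delta$, vanishing at $0$, by
$$
N_\delta'(t)=\eta(t/\delta)\,t^{q-1},\qquad P_\delta'(t)=\delta^{p-1}\xi(t/\delta)\qquad(t\ge0).
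$$
As $\delta\to0$ they converge uniformly to $N_0=|t|^q/q$ and $P_0=|t|^p/p$. They also satisfy $N_\delta(t)\le|t|^{q-p}P_\delta(t)$. Put
$$E_\delta(u)=\tfrac12D(u)+\int P_\delta(u).$$
Fix a real $G\in C_c^\infty(1,\infty)$, and extend it as an even function.

**5.1 LEMMA (The regularized equations).** *There is $\varepsilon_0>0$ such that the functions*
$$
f_{\delta,\varepsilon,a}(t)=N_\delta'(t)-P_\delta'(t)+\varepsilon G'(at),\qquad0<\delta\le\tfrac14,\quad|\varepsilon|\le\varepsilon_0,\quad|a-1|\le\varepsilon_0,
$$
*form a tame family. Their ground states $u_{\delta,\varepsilon,a}$ satisfy*
$$
\Big|\int G(u_{\delta,\varepsilon,a})-\int G(u_{\delta',\varepsilon',a'})\Big|\le C\Big(|\varepsilon|+|\varepsilon'|+\Big|\log\frac{\delta}{\delta'}\Big|\Big). \tag{5.2}
$$

*Proof.* On $[1,\infty)$, the function $t^{q-1}-t^{p-1}$ has positive derivative. For this function,
$$\gamma(t)=q-1+\frac{q-p}{t^{q-p}-1},$$
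which has negative derivative on $(1,\infty)$. For small $\varepsilon_0$, the term $\varepsilon G'(at)$ is small in $C^2$ and supported in a fixed compact subset of $(1,\infty)$. So (F1) and (F2) hold, with $\gamma(\infty)=q-1$.

On $(0,\delta]$ we have $\gamma\le\max\{1,p-1\}$. On $[\delta,1)$, the function $f/t^{q-1}=\eta(t/\delta)-t^{p-q}$ is negative and increasing, so $\gamma\le q-1$ there. This proves (F3).

On $(0,\frac12]$ we have
$$
(1-2^{p-q})P_\delta'\le|f|\le P_\delta'\le1,\qquad |tf'|+|\delta\,\partial_\delta f|\le CP_\delta' .
$$
This gives (T2), and (T1) and (T3) hold whenever the parameters converge.

Since $\partial_\delta f=0$ for $t\ge\frac12$, we also get $|\delta\,\partial_\delta f|\le C|f|$ everywhere. Moreover $|\partial_\varepsilon f|\le C|f|$. Now apply Lemma 4.4 with the parameters $\varepsilon$ and $\log\delta$, noting that $f_{\delta,0,a}$ does not depend on $a$. ∎

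**5.2 LEMMA (Sequences of bounded energy).** *Let $\delta_k\to\delta$ in $[0,\frac14]$, and let $u_k$ be symmetric decreasing with $E_{\delta_k}(u_k)\le C$. A subsequence converges almost everywhere and in $L^q_{\rm loc}$ to a function $u$, and*
$$
E_\delta(u)\le\liminf E_{\delta_k}(u_k),\qquad\int N_{\delta_k}(u_k)\to\int N_\delta(u),\qquad\int G(u_k)\to\int G(u).
$$

*Proof.* Let $\ell>0$. Since $\inf_kP_{\delta_k}(\ell)>0$, there is a ball $B$ outside which all $u_k\le\ell$. The functions $(u_k-\ell)_+$ are bounded in $H^s_0(B)$, hence precompact in $L^q$. Also $\int_{B^c}N_{\delta_k}(u_k)\le C\ell^{q-p}$. As $\ell$ is arbitrary, the claims follow from Helly's theorem and Fatou's lemma. ∎

*Proof of Theorem 2.1.* Rearrangement does not increase $D$. So Lemma 5.2 with $\delta_k=0$ shows that $\mathcal M\ne\emptyset$.

**Step 1: perturbed minimizers.** For $\delta>0$ consider the problem
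$$
\inf\Big\{E_\delta(u)-\varepsilon\int G(u)\ :\ u\in H^s,\ \int N_\delta(u)=\sigma\Big\}. \tag{5.3}
$$
On the constraint set, $\int|G(u)|\le C$ uniformly in $\delta$. By Lemma 5.2 there is a symmetric decreasing minimizer $u^{\delta,\varepsilon}$. It lies in $H^s$ because $P_\delta$ is quadratic near $0$. The functionals are $C^2$ on $H^s$, so the minimizer solves
$$
\Lambda u=\lambda N_\delta'(u)-P_\delta'(u)+\varepsilon G'(u) \tag{5.4}
$$
with a Lagrange multiplier $\lambda$. The linearized operator is nonnegative on the tangent space of the constraint, so it has at most one negative eigenvalue. Since $q<2^*$, the usual bootstrap shows that the minimizer is bounded.

Let $v\in\mathcal M$. In (5.3), use the multiple of $(v-\ell)_+$ that satisfies the constraint. Letting first $\delta\to0$ and then $\ell\to0$, we see that for fixed $\varepsilon$ the infimum is at most $I(\sigma)-\varepsilon\int G(v)+o(1)$ as $\delta\to0$. On the other hand, Lemma 5.2 gives $E_\delta(u^{\delta,\varepsilon})\ge I(\sigma)-o(1)$. Therefore, as $\delta\to0$,
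$$
\varepsilon\int G(u^{\delta,\varepsilon})\ge\varepsilon\int G(v)-o(1),\qquad\big|E_\delta(u^{\delta,\varepsilon})-I(\sigma)\big|\le C|\varepsilon|+o(1).
$$

Now let $v^+,v^-\in\mathcal M$. Choose $\delta_k\to0$ so fast that $u_k^\pm=u^{\delta_k,\pm1/k}$ satisfy $E_{\delta_k}(u_k^\pm)\to I(\sigma)$ and
$$
\int G(u_k^+)\ge\int G(v^+)-\frac1k,\qquad\int G(u_k^-)\le\int G(v^-)+\frac1k . \tag{5.5}
$$

**Step 2: comparison.** By Lemma 5.2, subsequences of $u_k^\pm$ converge to elements of $\mathcal M$. Test (5.4) with a nonzero $\varphi\ge0$ in $C_c^\infty$, supported in a small ball around the origin, and compare with the equation (1.2) for the limits. This shows that the multipliers satisfy $\lambda_k^\pm\to1$.

Suppose $u$ solves (5.4) with $\lambda>0$. Write $u(x)=a\tilde u(bx)$, where $a=\lambda^{-1/(q-p)}$ and $b^{2s}=a^{p-2}$. Then
$$\Lambda\tilde u=f_{\delta/a,\ \varepsilon a^{1-p},\ a}(\tilde u).$$
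For large $k$, the functions $\tilde u_k^\pm$ are therefore ground states for the family in Lemma 5.1, and $a_k^\pm,b_k^\pm\to1$. By (5.2),
$$
\Big|\int G(\tilde u_k^+)-\int G(\tilde u_k^-)\Big|\le C\Big(\frac1k+\Big|\log\frac{a_k^+}{a_k^-}\Big|\Big)\to0 .
$$
Also $\int G(\tilde u_k^\pm)-\int G(u_k^\pm)\to0$. So (5.5) gives $\int G(v^+)\le\int G(v^-)$. Exchanging $v^+$ and $v^-$ gives equality.

This holds for every $G\in C_c^\infty(1,\infty)$. Thus $v^+$ and $v^-$ have the same distribution function above the level $1$. Being symmetric decreasing, they coincide on a ball $\{|x|<\rho\}$ on which both exceed $1$.

**Step 3: unique continuation.** By (1.2), both $w=v^+-v^-$ and $\Lambda w$ vanish in this ball. So $K*w=0$ there. Each $\Delta^jK$ is a nonzero multiple of $|x|^{-n-2s-2j}$, so evaluating $\Delta^j(K*w)$ at the origin gives
$$
\int_\rho^\infty w(r)\,r^{-1-2s}\,r^{-2j}\,dr=0,\qquad j=0,1,2,\dots
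$$
By the Weierstrass theorem in the variable $r^{-2}$, $w=0$. Hence $\mathcal M$ consists of one function $U$.

Finally, let $u\not\equiv0$ be any optimizer of (1.1). Then $|u|$ and its rearrangement $|u|^*$ are optimizers too, and $D(u)=D(|u|)=D(|u|^*)$. The first equality forces $u$ to have constant phase. By the strict rearrangement inequality for $D$ [FS, Appendix A], the second forces $|u|$ to be a translate of $|u|^*$. Since $|u|^*$ is a multiple of a dilate of $U$, the proof is complete. ∎

## 6 The sharp fractional Nash inequality

For $p=1$ and $q=2$ the optimizer can be found from a linear problem. Let $\lambda_1$ be the lowest Dirichlet eigenvalue of $(-\Delta)^s$ in the unit ball of $\mathbb R^{n+2}$. Let $\varphi(|x|)$ be its positive eigenfunction, extended by zero, and define
$$
\Phi(x)=\int_{|x|}^\infty t\,\varphi(t)\,dt,\qquad x\in\mathbb R^n .
$$

**6.1 THEOREM (Optimizers for the fractional Nash inequality).** *For $n\ge1$ and $0<s<1$,*
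$$
\|u\|_2^{2+4s/n}\le\frac{n+2s}{n\,\lambda_1}\left(\frac{\|\Phi\|_2}{\|\Phi\|_1}\right)^{4s/n}\|(-\Delta)^{s/2}u\|_2^2\ \|u\|_1^{4s/n}. \tag{6.1}
$$
*Equality holds if and only if $u(x)=c\,\Phi(b(x-x_0))$. In particular, every optimizer has compact support.*

*Proof.* We have $\Lambda U=U-1$ where $U>0$. This equation cannot hold on all of $\mathbb R^n$, because $U\in H^s$ and $1\notin H^{-s}$. So the support of $U$ is a ball of finite radius $R$.

Since $U$ minimizes $E(u)-I(\frac12\|u\|_2^2)$ and the $L^1$ norm is convex,
$$
D(U,v-U)+\|v\|_1-\|U\|_1\ge\int U(v-U)\qquad\text{for all }v\in X .
$$
Take $v=U(\cdot+y)$, and add the inequality with the roles of $U$ and $v$ exchanged. This gives $D(v-U)\le\|v-U\|_2^2$, that is,
$$
\int\big(|k|^{2s}-1\big)\,|e^{ik\cdot y}-1|^2\,|\widehat U(k)|^2\,dk\le0 .
$$
Dividing by $|y|^2$ and using Fatou's lemma on $\{|k|>1\}$, we find that $\nabla U\in H^s$. Thus $\partial_1U=x_1\dot U$ is a Dirichlet eigenfunction of $\Lambda$ in the ball of radius $R$, with eigenvalue $1$.

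By Bochner's relation, the map $\phi(|\cdot|)\mapsto x_1\phi(|x|)$, from radial functions on $\mathbb R^{n+2}$ to functions on $\mathbb R^n$, is a multiple of an $L^2$ isometry and intertwines the two fractional Laplacians (see [DKK]). So $-\dot U$ is a nonnegative Dirichlet eigenfunction in the ball of radius $R$ in $\mathbb R^{n+2}$, and it must be the lowest one. Hence $R^{2s}=\lambda_1$, and $U$ is a multiple of $\Phi(x/R)$.

Minimality under the dilations of Section 5 gives $sD(U)=\frac n2\|U\|_1$. With (5.1), this yields $\|U\|_2^2=\frac{n+2s}nD(U)$. The sharp constant is therefore $\frac{n+2s}n(\|U\|_2/\|U\|_1)^{4s/n}$, which equals the constant in (6.1). Theorem 2.1 gives the cases of equality. ∎

**6.2 Remark (The case $s=1$).** For $s=1$, $\lambda_1$ is also the lowest positive radial Neumann eigenvalue of the unit ball $B\subset\mathbb R^n$, and $\Phi$ is the corresponding eigenfunction minus its boundary value. Then $\|\Phi\|_2^2/\|\Phi\|_1^2=(n+2)/(2|B|)$, and (6.1) becomes the inequality of [CLo, CL].
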